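\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{Global minimality of Pearl vortices\\ in thin superconducting films}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study vortices in a thin superconducting film coupled to the magnetic field in the surrounding space. The film is described by a two-dimensional Ginzburg--Landau energy with a non-local magnetic term, whose only parameter is the Pearl length. For every value of this parameter we prove that the axially symmetric Pearl vortex is the unique minimizer, up to the invariances of the energy, among all finite energy configurations of non-zero degree. We also establish strict monotonicity and the exact algebraic decay of its magnetic field and order parameter.
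\end{abstract}

\noindent\emph{Keywords}: Ginzburg--Landau vortices, thin films, non-local variational problems, rearrangement

\section{Introduction}

Most superconducting devices are made of thin films, and their performance is often limited by the motion of {\em vortices}, the defects through which quantized magnetic flux crosses a superconductor \cite{tinkham}. In a bulk sample the current around a vortex is screened exponentially. In a film thinner than the penetration depth the magnetic energy is stored almost entirely outside the material, and screening is much weaker. Pearl found in 1964 that the current then decays like $r^{-2}$ and the normal field like $r^{-3}$, beyond a distance now called the Pearl length \cite{pearl}. These {\em Pearl vortices} have been imaged directly \cite{tafuri}, and they underlie the theory of vortex unbinding in two-dimensional superconductors \cite{bmo}.

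Pearl's calculation treats the vortex core as a point. When the core is resolved by the Ginzburg--Landau theory, the problem becomes nonlinear as well as non-local, and it has mainly been studied numerically \cite{brandt,brv}. Recent computations for dilute vortex lattices with large cores did not detect Pearl's power laws \cite{brv}. The thin film limits of \cite{cdg,abg} concern regimes in which the field induced by the film disappears from the limiting energy.

The mathematical theory is much more complete for straight vortex lines in the bulk, for which the magnetic energy is local. Symmetric vortices were constructed by Berger and Chen \cite{bc}, and their stability was determined by Gustafson and Sigal \cite{gs}. Whether the symmetric vortex of degree one minimizes the energy among {\em all} configurations of that degree is a harder question, which goes back to Jaffe and Taubes \cite{jt}. Apart from the self-dual case, it was answered by Rivi\`ere for large Ginzburg--Landau parameter \cite{riviere}, and very recently by Murakami for all values of the parameter \cite{mur2} (see also \cite{mur1}). For the problem without magnetic field we refer to \cite{mironescu,clwy}. To our knowledge, the corresponding question for the Pearl vortex has remained open for every finite Pearl length.

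In this paper we answer it for all Pearl lengths. The outline of our lower bound is that of \cite{mur2}. One bounds the current and field energies in terms of the modulus of the order parameter, reduces to a single unit degree by an {\em unwinding inequality}, and rearranges the modulus with the help of a {\em calibrated distance} with convex sublevel sets. We prove the versions of these steps that we need. The obstacle specific to films is that rearrangement acts on the non-local energy in the wrong direction: it increases the Coulomb energy of the flux. We overcome this by a weighted Hardy-type inequality, which replaces the non-local term by a local one and is sharp on the Pearl vortex. This inequality is useful only if its weight, the ratio of the vector potential to the current, is monotone. We deduce this monotonicity from convexity properties of the profile in the variable $r^2$, by a two-point maximum principle.

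The paper is organized in the following way. Sec.~\ref{s:model} introduces the model, and Sec.~\ref{s:main} contains the variational setting and the main theorem. Auxiliary results are collected in Sec.~\ref{s:lems}. The theorem is proved in Sec.~\ref{s:proof}, which closes with some open questions. The Appendix treats a linear operator used throughout.

\section{Model}\label{s:model}

Consider a film of thickness $d_0$, penetration depth $\lambda_0$ and coherence length $\xi_0$, in the absence of an applied field. When $d_0\ll\min(\lambda_0,\xi_0)$, the order parameter $u$ and the vector potential $\mathbf A$ may be taken constant across the thickness. With lengths measured in units of $\xi_0$, the Ginzburg--Landau energy \cite{tinkham} then becomes a multiple of
\begin{equation}\label{E3}
\int_{\R^2}\Big(|\nabla u-iAu|^2+W(|u|)\Big)dx+\frac\Lambda2\int_{\R^3}|\curl\mathbf A|^2\,dx\,dz,
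\qquad W(t):=\tfrac12(1-t^2)^2 .
\end{equation}
Here $A$ is the tangential part of $\mathbf A$ on the plane $z=0$, and $\Lambda=2\lambda_0^2/(d_0\xi_0)$ is the dimensionless {\em Pearl length}.

We choose the gauge in which $\operatorname{div}A=0$. For given $A$ the last term in \eqref{E3} is smallest when $\mathbf A$ is the harmonic extension of $A$ to the two half-spaces. This leads to the energy
\begin{equation}\label{E}
E(u,A):=\int_{\R^2}\Big(|\nabla u-iAu|^2+W(|u|)\Big)dx+\Lambda\|A\|_{1/2}^2,
\end{equation}
where $\|A\|_{1/2}^2:=\int_{\R^2}A\cdot|\nabla|A\,dx$ and $|\nabla|:=(-\Delta)^{1/2}$. The field normal to the film is $\curl A$.

\section{Variational formulation and statement of the main result}\label{s:main}

Let $u\in H^1_{\rm loc}(\R^2;\mathbb C)$ and $A\in\dot H^{1/2}(\R^2;\R^2)\subset L^4$ satisfy $E(u,A)<\infty$. Denote by $u_\varepsilon$ the standard mollification of $u/\max(1,|u|)$. We show in Lemma~\ref{l:approx} that $|u_\varepsilon|\to1$ at infinity and that the winding number of $u_\varepsilon$ on large circles does not depend on $\varepsilon$. We call this number $\deg u$, and minimize $E$ over
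\[
\cA:=\big\{(u,A)\in H^1_{\rm loc}\times\dot H^{1/2}:\ \operatorname{div}A=0,\ E(u,A)<\infty,\ \deg u\ne0\big\}.
\]
The Euler--Lagrange equations are
\begin{equation}\label{EL}
-(\nabla-iA)^2u=(1-|u|^2)u,\qquad \Lambda|\nabla|A=\operatorname{Im}\big(\bar u(\nabla-iA)u\big).
\end{equation}
We write $(r,\vartheta)$ for polar coordinates. Our result is as follows.

\begin{theorem}[{\bf existence, uniqueness, symmetry, monotonicity and decay of Pearl vortices}]\label{t}
For every $\Lambda>0$ the energy $E$ has a minimizer over $\cA$ of the form
\[
u_0=F(r)e^{i\vartheta},\qquad A_0=a(r)\nabla\vartheta .
\]
It is the only minimizer, up to translations, multiplication of $u$ by a constant of modulus one, and the conjugation $(u,A)\mapsto(\bar u,-A)$. It is a smooth solution of \eqref{EL}. The functions $F$ and $a$ increase strictly from $0$ to $1$, the field $B=\curl A_0$ is positive and strictly decreasing in $r$, and
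\begin{equation}\label{decay}
\lim_{r\to\infty}r(1-a)=\Lambda,\qquad\lim_{r\to\infty}r^3B=\Lambda,\qquad\lim_{r\to\infty}r^4(1-F^2)=\Lambda^2 .
\end{equation}
\end{theorem}

\section{Some auxiliary lemmas}\label{s:lems}

We begin with the symmetric problem. Put
\[
b=1-a,\qquad U=a/r^2,\qquad\phi=F/r,\qquad\rho=F^2,\qquad y=rF'/F .
\]
By Bochner's relation \cite[Ch.~IV, \S3]{sw}, $|\nabla|$ acts on the planar field $U(|x|)x^\perp$ as it acts on the radial function $U$ on $\R^4$. We therefore regard $U$, $\phi$ and $\rho$ as radial functions on $\R^4$. Equations \eqref{EL} become
\begin{align}
F''+\frac{F'}r&=\Big(\frac{b^2}{r^2}-1+F^2\Big)F,\label{eqF}\\
(\Lambda|\nabla|+\rho)U&=\phi^2\qquad\text{in }\R^4 .\label{eqU}
\end{align}
The operators $\cG=(1+\Lambda|\nabla|)^{-1}$ and $\cR=(\Lambda|\nabla|+\rho)^{-1}$ are described in Lemma~\ref{l:R}.

A dot denotes the derivative with respect to $\xi:=r^2/2$. Smooth radial functions are smooth functions of $\xi\in[0,\infty)$, and $\Delta(V/r^2)=\ddot V$ for radial $V$ on $\R^4\setminus\{0\}$. We set
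\[
B=-\dot b,\qquad w=\ddot b=-\Delta U,\qquad\eta=-\dot y .
\]
Let $\cB$ be the class of smooth functions $b$ of $\xi\ge0$ such that $b(0)=1$ and $b,B,w$ are nonnegative and nonincreasing. Let $\cF$ be the class of functions $F=r\phi$ such that $\phi,\rho\in C^\infty\cap C_b^2(\R^4)$, the functions $y$ and $\eta$ are nonnegative and nonincreasing, and
\begin{equation}\label{Fbd}
r/\sqrt{4+r^2}\le F\le1 .
\end{equation}
For $F\in\cF$ we have $y\le y(0)=1$, so $\phi$ is nonincreasing. Also $y\to0$ at infinity, because $F$ is bounded. The first two lemmas show that the equations carry each class into the other.

\begin{lemma}[{\bf the modulus}]\label{l:F}
Let $b\in\cB$ and let $\underline F$ be a smooth subsolution of \eqref{eqF} satisfying \eqref{Fbd}. Then \eqref{eqF} has a solution $F\in\cF$ with $F\ge\underline F$.
\end{lemma}

\begin{proof}
Since $1$ is a supersolution, there is a solution on $(0,\infty)$ with $\underline F\le F\le1$. The function $\phi\le1/r$ satisfies
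\begin{equation}\label{eqphi}
-\Delta\phi=\big(1-r^2\phi^2+(1+b)U\big)\phi\qquad\text{in }\R^4\setminus\{0\},
\end{equation}
and the factor in parentheses is bounded. Hence the singularity is removable and $\phi$ is smooth. Equation \eqref{eqF} bounds $F'$ and $F''$ for $r\ge1$, so $\phi,\rho\in C^2_b$.

Suppose that $F'<0$ on a maximal interval $(r_1,r_2)$. Then $r_1>0$, and $(rF')'/(rF)=b^2/r^2-1+F^2$ is nonpositive at $r_1$ and strictly decreasing on the interval. Thus $rF'$ decreases there and $r_2=\infty$, which contradicts \eqref{Fbd}. Hence $y\ge0$.

We next use the following observation. Let $V\in C^2[0,\infty)$ satisfy $\xi\ddot V+p\dot V=S$, with $p$ continuous and $p(0)>0$. Assume that $S$ is strictly increasing on every interval on which $\dot V>0$. Then either $\dot V\le0$ everywhere, or $\dot V>0$ for all large $\xi$. Indeed, $S\ge0$ at the left end of a maximal such interval, while $S\le0$ at a finite right end.

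Equation \eqref{eqF} is equivalent to
\begin{equation}\label{ric}
ry'=2\xi\dot y=b^2-y^2-2\xi(1-\rho).
\end{equation}
Differentiating twice and using $\dot\rho=\rho y/\xi=2\phi^2y$, we get
\begin{align*}
\xi\ddot y+(1+y)\dot y&=\rho(1+y)-1-bB,\\
\xi\ddot\eta+(2+y)\dot\eta&=\eta^2+\rho\eta-2\phi^2y(1+y)-B^2-bw .
\end{align*}
The observation applies to the first equation. If $y\ge0$ were eventually strictly increasing, $F$ would be unbounded. Hence $\eta\ge0$, and both $y$ and $\phi$ are nonincreasing. The observation now applies to the second equation. If $\eta\ge0$ were eventually strictly increasing, $y$ would become negative. Hence $\dot\eta\le0$.
\end{proof}

\begin{lemma}[{\bf the field}]\label{l:b}
Let $F\in\cF$, $U=\cR\phi^2$ and $b=1-r^2U$. Then $b\in\cB$, $b>0$, $w>0$, and $rb\to\Lambda$ as $r\to\infty$. The function $U$ is nonincreasing in $r$, satisfies $0<U\le1/(\Lambda r)$, and does not decrease when $F$ is replaced by a larger element of $\cF$. Moreover,
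\begin{equation}\label{Theta}
-\Delta(\phi^2b)=\phi^2\Theta-\rho w,\qquad\Theta:=4yB+2b\Big(\eta+y\,\frac{1-y}\xi\Big),
\end{equation}
and $\Theta$ is nonnegative and nonincreasing.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:R}, $U\in C^\infty\cap C^2_b$ is positive and nonincreasing. It is the limit of the iterates of $V\mapsto\cG[(1-\rho)V+\rho r^{-2}]$, starting from zero. Since $\cG r^{-2}<r^{-2}$, induction gives $U\le\cG r^{-2}$. Hence $b>0$ and $U\le1/(\Lambda r)$. If $\tilde U$ corresponds to $\tilde F\ge F$, then
\[
(\Lambda|\nabla|+\tilde\rho)(\tilde U-U)=(\tilde\rho-\rho)b/r^2\ge0,
\]
so $\tilde U\ge U$. For $\lambda>1$ the function $U_\lambda(r)=\lambda^2U(\lambda r)$ satisfies
\[
(\Lambda|\nabla|+\rho)(U_\lambda-U)=\big(\lambda\rho(\lambda r)-\rho(r)\big)b(\lambda r)/r^2\ge0 .
\]
Thus $a(\lambda r)\ge a(r)$, that is, $B\ge0$.

Identity \eqref{Theta} follows from $\Delta(\phi^2b)=\partial_\xi^2(\rho b)$ and $\ddot\rho=-2\phi^2(\eta+y(1-y)/\xi)$. We have $\Theta\ge0$ and $\Theta\not\equiv0$. Applying $-\Delta$ to $U=\cG[U+\phi^2b]$, where $\phi^2b=\phi^2-\rho U\in C_b^2$, we find
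\[
w=\cR(\phi^2\Theta)>0 .
\]
In particular, $B$ is decreasing. The quotient $(1-y)/\xi$ is the mean of $\eta$ over $(0,\xi)$, so it is nonincreasing. Therefore $\Theta$ is nonincreasing, and so is $w$ by Lemma~\ref{l:R}. This proves $b\in\cB$.

For the decay we convolve with the fundamental solution of the linearization at infinity, as is done for the tails of N\'eel walls in \cite{cm}. By Lemma~\ref{l:R}(iii),
\[
b/r^2=\cG\big[\Lambda r^{-3}+(1-\rho)b/r^2\big].
\]
Since $0\le(1-\rho)b\le4/(4+r^2)$, the same lemma gives $rb\to\Lambda$.
\end{proof}

We call $(F,b)\in\cF\times\cB$ a {\em profile} if \eqref{eqF} holds and $U=\cR\phi^2$. A profile is constructed in Sec.~\ref{s:proof}. For the rest of this section we fix one and define
\begin{equation}\label{n}
n(r):=\frac a{F^2b}=\frac U{\phi^2b},\qquad\text{so that}\qquad\Lambda|\nabla|U=\frac Un,\qquad 1+nF^2=\frac1b .
\end{equation}
The function $n$ is smooth and positive, and $n/r\to1/\Lambda$ at infinity.

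\begin{lemma}[{\bf monotonicity of the weight}]\label{l:n}
The function $n$ is nondecreasing.
\end{lemma}

\begin{proof}
Let $\nu=1/n$ and suppose that the claim fails. Since $\nu>0$ and $\nu\to0$ at infinity, $\nu(r_2)-\nu(r_1)$ attains a positive maximum over $0\le r_1\le r_2$. Fix a maximizing pair and write $\nu_i=\nu(r_i)$. Then
\begin{equation}\label{order}
\nu\ge\nu_1\ \text{ on }[0,r_2],\qquad\nu\le\nu_2\ \text{ on }[r_1,\infty).
\end{equation}
Thus $\nabla\nu=0$ at both radii, and $\Delta\nu(r_1)\ge0\ge\Delta\nu(r_2)$, also when $r_1=0$. We have $\nu U=\phi^2b$ and $\nu+\rho=\phi^2/U$. At a critical point of $\nu$, identity \eqref{Theta} therefore gives
\[
U\Delta\nu=\phi^2\Big(\frac wU-\Theta\Big).
\]
Since $\Theta$ is nonincreasing, it follows that
\begin{equation}\label{wU}
(w/U)(r_1)\ge(w/U)(r_2).
\end{equation}

On the other hand, $\Lambda^2w=\Lambda|\nabla|(\nu U)$. The singular integral formula for $|\nabla|$ yields, at $|x|=r_i$,
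\begin{equation}\label{nonloc}
\Lambda^2\frac wU=\nu_i^2+c\Lambda\int_0^\infty k(r_i,s)\big(\nu_i-\nu(s)\big)s^3\,ds,\qquad k(r,s):=\frac{U(s)}{U(r)}K(r,s).
\end{equation}
Here $c>0$, and $K(r,s)=K(s,r)$ is the mean of $|x-x'|^{-5}$ over $|x'|=s$ for $|x|=r$. The integral converges absolutely because $\nabla\nu(x)=0$.

The function $|x|^{-5}$ is subharmonic in $\R^4\setminus\{0\}$, so $K(r,s)$ increases in $r$ for $r<s$. As $U$ is nonincreasing, the same is true of $k$. For $r>s$ we have $k(r,s)=U(s)K(s/r,1)/(r^3a(r))$, which decreases in $r$. With $k_i=k(r_i,s)$, write
\[
k_2(\nu_2-\nu)-k_1(\nu_1-\nu)=
\begin{cases}
k_2(\nu_2-\nu_1)+(k_1-k_2)(\nu-\nu_1),&s<r_1,\\
k_2(\nu_2-\nu)+k_1(\nu-\nu_1),&r_1<s<r_2,\\
k_1(\nu_2-\nu_1)+(k_2-k_1)(\nu_2-\nu),&s>r_2 .
\end{cases}
\]
Each expression is nonnegative by \eqref{order}. Since $\nu_2>\nu_1$, formula \eqref{nonloc} contradicts \eqref{wU}.
\end{proof}

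The next lemma replaces the non-local energy by a local one. Its weight depends only on the areas of the level sets, and not on their shapes or positions.

\begin{lemma}[{\bf a Hardy-type inequality}]\label{l:hardy}
Let $h\ge0$ be a Lipschitz function with compact support in $\R^2$, and define $\varrho$ by $\pi\varrho(t)^2=|\{h>t\}|$. Then
\[
\|h\|_{1/2}^2\le\Lambda\int_{\R^2}n\big(\varrho(h(x))\big)\,|\nabla h|^2\,dx .
\]
\end{lemma}

\begin{proof}
Let $U(r,z)$ be the Poisson extension of $U$ to $\R^4\times(0,\infty)$. Then $-U_z$ and $U_{zz}$ are the extensions of the positive functions $P:=U/(\Lambda n)$ and $w$. Hence $\zeta(r,z):=-U_z(r,z)/P(r)$ decreases in $z$ from $1$ to $0$. Put $n_0(r)=\int_0^\infty\zeta^2dz$. Newton's theorem in $\R^4$, applied to $-\Delta U(\cdot,z)=U_{zz}$, and an integration by parts in $z$ give
\begin{equation}\label{two}
\int_0^\infty\min(r,s)^2U_{zz}(s,z)\,s\,ds=2r^2U(r,z),\qquad\int_0^\infty|\zeta_z|\,U(r,z)\,dz=P(\Lambda n-n_0).
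\end{equation}
In particular, $n_0\le\Lambda n$.

Extend $h$ to $\R^2\times(0,\infty)$ by
\[
\tilde h(x,z)=\int_0^{h(x)}\zeta(\varrho(t),z)\,dt .
\]
Then $\|h\|^2_{1/2}\le\iint|\nabla\tilde h|^2$. Let $e(t)=\int_{\{h=t\}}|\nabla h|\,d\mathcal H^1$. By the coarea formula, the horizontal derivatives contribute $\int n_0(\varrho(t))e(t)\,dt$. For the vertical derivative,
\[
\int_{\R^2}\tilde h_z^2\,dx=\pi\iint\min(\varrho(t),\varrho(t'))^2\,|\zeta_z(\varrho(t),z)|\,|\zeta_z(\varrho(t'),z)|\,dt\,dt',
\]
with $t,t'\in(0,\max h)$. The isoperimetric and Cauchy--Schwarz inequalities give $0<|\varrho'|<\infty$ and $e\ge2\pi\varrho/|\varrho'|$ for almost every such $t$ (see \cite{talenti}).

We apply the Schur test with the weight $\lambda(t)=\varrho P(\varrho)|\varrho'|$. That is, we insert the factor $\frac12(\lambda(t')/\lambda(t)+\lambda(t)/\lambda(t'))\ge1$ and use the symmetry in $t,t'$. Since $|\zeta_z|P=U_{zz}$ and $\varrho$ is monotone, the first identity in \eqref{two} yields
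\[
\int_{\R^2}\tilde h_z^2\,dx\le2\pi\int\frac{|\zeta_z(\varrho,z)|\,\varrho^2U(\varrho,z)}{\lambda(t)}\,dt .
\]
By the second identity, the integral of this over $z$ is
\[
\int(\Lambda n-n_0)(\varrho)\frac{2\pi\varrho}{|\varrho'|}\,dt\le\int(\Lambda n-n_0)(\varrho)\,e\,dt .
\]
Adding the horizontal contribution finishes the proof.
\end{proof}

We now turn to configurations without symmetry. We call $u$ {\em regular} if it is smooth and Lipschitz, $|u|\le1$, and $|u|\to1$ at infinity.

\begin{lemma}[{\bf approximation}]\label{l:approx}
If $E(u,A)<\infty$, then $u_\varepsilon$ is regular, its winding number at infinity is independent of $\varepsilon$, and $\limsup_{\varepsilon\to0}E(u_\varepsilon,A)\le E(u,A)$.
\end{lemma}

\begin{proof}
Replacing $u$ by $u/\max(1,|u|)$ does not increase $E$, so assume $|u|\le1$. Write $\tau_k$ for translation by $k$. The function $(\nabla-iA)u_\varepsilon$ differs from the mollification of $(\nabla-iA)u$ by $i((Au)_\varepsilon-Au_\varepsilon)$. The $L^2$ norm of this difference is at most
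\[
\sup_{|k|\le\varepsilon}\|\tau_kA-A\|_{L^2}\le C\varepsilon^{1/2}\|A\|_{1/2}.
\]
Also,
\[
\big\|(|u|^2)_\varepsilon-|u_\varepsilon|^2\big\|_{L^2}\le\sup_{|k|\le\varepsilon}\|\tau_ku-u\|^2_{L^4}.
\]
The right-hand side is finite and tends to zero, since $u$ is bounded and $\nabla u\in L^2+L^4$. Thus the energies converge. The function $1-|u_\varepsilon|^2$ is Lipschitz and square integrable, so it vanishes at infinity. By equicontinuity in $\varepsilon$ this holds locally uniformly in $\varepsilon>0$, and the winding number is constant.
\end{proof}

For regular $u$ we have $u_\varepsilon\to u$ uniformly, so $\deg u$ is the usual winding number. Fix $(u,A)\in\cA$ with $u$ regular. Put $f=|u|$, write $u=fe^{i\chi}$ locally where $f>0$, and set $q=\nabla\chi-A$. There,
\[
|\nabla u-iAu|^2=|\nabla f|^2+f^2|q|^2 .
\]
Let $\delta\in(0,\frac12)$ be a regular value of $f$, and let $Z_1,\dots,Z_N$ be the components of $\{f\le\delta\}$. Let $\cT$ be the space of compactly supported Lipschitz functions $h$ that take a constant value $h_i$ on each $Z_i$, and put
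\[
Q(h):=\int_{\{f>\delta\}}\frac{|\nabla h|^2}{f^2}\,dx+\frac1\Lambda\|h\|^2_{1/2}.
\]
The following is a non-local counterpart of the unwinding inequality of \cite{mur2}. We derive it from Foster's identity for electrical networks \cite{foster}.

\begin{lemma}[{\bf unwinding}]\label{l:unw}
There is a point $x_0\in\R^2$ such that
\[
\int_{\{f>\delta\}}f^2|q|^2dx+\Lambda\|A\|_{1/2}^2\ge\sup_{h\in\cT}\big(4\pi h(x_0)-Q(h)\big).
\]
\end{lemma}

\begin{proof}
Let $d_i$ be the total winding number of $u$ along $\partial Z_i$, so that $\sum d_i=\deg u\ne0$. For $h\in\cT$, Stokes' theorem and Young's inequality give
\begin{equation}\label{dual}
4\pi\sum_id_ih_i=-2\int_{\{f>\delta\}}\nabla^\perp h\cdot(q+A)\,dx\le\int_{\{f>\delta\}}f^2|q|^2dx+\Lambda\|A\|^2_{1/2}+Q(h).
\end{equation}
The infimum of $Q(h)$ for prescribed $(h_1,\dots,h_N)$ is a quadratic form $L$ on $\R^N$. It is positive definite because $\dot H^{1/2}\subset L^4$. Like $Q$, it does not increase under $h\mapsto h_+$ and $h\mapsto\min(h,1)$. Testing these properties on $e_i-\varepsilon e_j$ and $(1,\dots,1)+\varepsilon e_i$ shows that
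\[
L(h)=\sum_{i<j}c_{ij}(h_i-h_j)^2+\sum_ic_ih_i^2,\qquad c_{ij}=c_{ji}\ge0,\quad c_i\ge0 .
\]
Let $G$ be the inverse of the matrix of $L$. The supremum of $4\pi\sum d_ih_i-Q(h)$ equals $4\pi^2\,d\cdot Gd$, and that of $4\pi h_i-Q(h)$ equals $4\pi^2G_{ii}$. It therefore suffices to show that
\begin{equation}\label{lattice}
d\cdot Gd\ge\min_iG_{ii}\qquad\text{for all }d\in\Z^N\text{ with }\textstyle\sum d_i\ne0 .
\end{equation}

Let $d$ minimize the left-hand side. We may assume that all $d_i\ne0$. Indeed, a principal submatrix of $G$ is the inverse of the form obtained by minimizing $L$ over the other coordinates, and that form has the same properties as $L$. Put $\psi=Gd$ and $r_{ij}=G_{ii}+G_{jj}-2G_{ij}$. Comparing $d$ with $d-\operatorname{sgn}(d_i)(e_i-e_j)$ gives
\[
r_{ij}\ge2\operatorname{sgn}(d_i)(\psi_i-\psi_j).
\]
Multiply by $c_{ij}/2$ and sum over $i\ne j$. We use Foster's identity $\operatorname{tr}(LG)=N$ on the left and $L\psi=d$ on the right, and obtain
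\[
N-\sum_ic_iG_{ii}\ge\sum_i|d_i|-\sum_ic_i|\psi_i| .
\]
Since $\sum|d_i|\ge N$ and $\sum c_i>0$, some index satisfies $G_{ii}\le|\psi_i|$.

For $0<t<\max\psi$ and $S=\{i:\psi_i>t\}$ we have
\[
\sum_{i\in S}d_i=\sum_{i\in S,\,j\notin S}c_{ij}(\psi_i-\psi_j)+\sum_{i\in S}c_i\psi_i .
\]
This integer is positive because $L(1_S)>0$, so it is at least one. Integration in $t$ gives $d\cdot\psi_+\ge\max\psi_+$. Likewise $-d\cdot\psi_-\ge\max\psi_-$. Hence $d\cdot Gd\ge\max|\psi_i|$, and \eqref{lattice} follows.
\end{proof}

Let $f^*(r)$ be the radially nondecreasing rearrangement of $f$. It is Lipschitz \cite{baernstein}, with $f^*(0)=0$ and $f^*(\infty)=1$. Set $\gamma(t)=(f^*)'(r)$ if $f^*(r)=t$ at a point where the derivative exists and is positive, and $\gamma(t)=0$ otherwise. Then $\gamma(f^*)=(f^*)'$ almost everywhere. Finally, put
\[
v=\min\{(f-\delta)_+,1-2\delta\},\qquad V=\min\{(f^*-\delta)_+,1-2\delta\}.
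\]

\begin{lemma}[{\bf rearrangement}]\label{l:rearr}
For every $x_0\in\R^2$,
\begin{multline*}
\int_{\R^2}|\nabla v|^2dx+\sup_{h\in\cT}\big(4\pi h(x_0)-Q(h)\big)\\
\ge2\pi\int_0^\infty\Big(r^2V'^2+\frac{V^2}{1+nV^2}\Big)\frac{dr}r+\int_{\{\delta<f<1-\delta\}}\big(|\nabla f|-\gamma(f)\big)^2dx .
\end{multline*}
\end{lemma}

\begin{proof}
We may take $x_0=0$. The function $V$ vanishes exactly on an interval $[0,r_0]$ with $r_0>0$, and is constant for large $r$.

\smallskip\noindent{\bf Step 1.} We factor the radial current into monotone parts. Put $\beta=(1+nV^2)^{-1}$ and $J=\beta V^2/r$. Since $n'\ge0$ by Lemma~\ref{l:n},
\[
J'\le\beta\Big(\frac{2VV'}r-\frac{V^2}{r^2}\Big)\le V'^2 .
\]
For $r>r_0$ let $\kappa=V^{-2}$, so that
\begin{equation}\label{logJ}
J=\frac1{r(\kappa+n)},\qquad\frac{J'}J=-\frac1r-\frac{\kappa'+n'}{\kappa+n}.
\end{equation}
The negative part $(J'/J)_-$ is at most $1/r+n'/n$. Define $g=1$ on $[0,r_0]$, $g=\exp(-\int_{r_0}^r(J'/J)_-)$ for $r>r_0$, and $m=J/g$. Then $g$ is nonincreasing, $m$ is nondecreasing, and
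\begin{equation}\label{gm}
J=gm,\qquad g\,m'=(J')_+\le V'^2 .
\end{equation}
Where $m'>0$ we have $m'/m=J'/J\le-\kappa'/(\kappa+n)$. Hence
\[
X:=-(\kappa m)'-nm'\ge0\qquad\text{on }(r_0,\infty).
\]
Both $m'$ and $X$ vanish on intervals where $V$ is constant. Also, $J$ and $g$ are $O(r^{-2})$ at infinity.

Let $R(x)$ be the least $r$ with $V(r)=v(x)$. By \eqref{gm}, $m(R(x))$ is a continuous function of $v(x)$, and it vanishes where $v=0$.

\smallskip\noindent{\bf Step 2.} We construct the calibrated distance. For $\omega\in\mathbb S^1$ put
\[
\mu_\omega(\ell)=\min_{x\cdot\omega=\ell}m(R(x)),\qquad Y(x)=\sup_{\omega\in\mathbb S^1}\int_0^{(x\cdot\omega)_+}\mu_\omega(\ell)\,d\ell .
\]
Then $Y(0)=0$ and the sets $\{Y\le t\}$ are compact and convex. Each function under the supremum has gradient bounded by the continuous function $m(R)$, so
\begin{equation}\label{gradY}
|\nabla Y|\le m(R)\qquad\text{a.e.}
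\end{equation}

Let $\Omega_s=\{v\le V(s)\}$. By \eqref{gm} and Sard's theorem, for $dm$-almost every $s$ this is a compact set with smooth boundary. Denote the length of the boundary by $2\pi p(s)$. The isoperimetric inequality gives $p(s)\ge s$. Let $k_s(\omega)$ be the measure of the set of $\ell>0$ for which the line $x\cdot\omega=\ell$ meets $\Omega_s$. Almost every such line meets $\partial\Omega_s$ at least twice. By Crofton's formula \cite{santalo}, the mean of $k_s$ over $\mathbb S^1$ is therefore at most $p(s)$.

The number $\mu_\omega(\ell)$ is the $dm$-measure of the set of $s$ for which the line misses $\Omega_s$. Hence
\[
\int_0^\ell\mu_\omega\ge\int(\ell-k_s(\omega))_+\,dm(s).
\]
Take for $\ell$ the support function of $\{Y\le t\}$ in the direction $\omega$, so that the left-hand side is at most $t$. Its mean $\bar\ell$ is the perimeter of this set divided by $2\pi$. Averaging over $\omega$ and using Jensen's inequality, we obtain $Y_1(\bar\ell)\le t$, where
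\[
Y_1(\tau):=\int(\tau-p(s))_+\,dm(s),\qquad m_1:=Y_1'\le m .
\]
The function $Y_1$ vanishes up to some $\tau_0\ge r_0$ and then increases strictly to infinity. Define $\sigma(x)\ge\tau_0$ by $Y_1(\sigma)=Y$. We have shown that $\{\sigma\le\tau\}$ has perimeter at most $2\pi\tau$, and hence area at most $\pi\tau^2$. By the coarea formula, every Borel function $\Psi\ge0$ satisfies
\begin{equation}\label{marg}
\int_{\R^2}\Psi(\sigma)|\nabla Y|\,dx\le2\pi\int_{r_0}^\infty\Psi\,m\,r\,dr .
\end{equation}

\smallskip\noindent{\bf Step 3.} For $T>\tau_0$ consider
\[
h(x)=\int_{\min(\sigma(x),T)}^Tg\,m_1\,d\tau .
\]
This is a Lipschitz function of $Y$, with $|\nabla h|\le g(\sigma)|\nabla Y|$. By \eqref{gradY} it belongs to $\cT$. The area bound gives $\varrho(h(x))\le\sigma(x)$ in the notation of Lemma~\ref{l:hardy}. Using Lemmas~\ref{l:n} and~\ref{l:hardy}, the inequality $f\ge v$ and \eqref{gradY}, we get
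\[
Q(h)\le\int_{\{v>0\}}c(R,\sigma)|\nabla Y|\,dx,\qquad c(r,\tau):=g(\tau)^2\big(\kappa(r)+n(\tau)\big)m(r).
\]
The product $\kappa m=\beta/(rg)$ is locally Lipschitz on $[r_0,\infty)$. Put $\Phi(r)=\int_r^\infty g^2X\ge0$. Then
\[
\partial_r\big(c(r,\tau)-\Phi(r)\big)=\big(g(r)^2-g(\tau)^2\big)X(r)+g(\tau)^2m'(r)\big(n(\tau)-n(r)\big).
\]
This is nonnegative for $r<\tau$ and nonpositive for $r>\tau$. Therefore
\[
c(r,\tau)\le\Phi(r)+\Psi(\tau),\qquad\Psi(\tau):=c(\tau,\tau)-\Phi(\tau).
\]
Taking $r$ large shows that $\Psi\ge0$. The function $\Phi m$ is constant on intervals where $V$ is constant, so equimeasurability gives $\int_{\{v>0\}}\Phi(R)m(R)\,dx=2\pi\int_{r_0}^\infty\Phi m\,r\,dr$. Together with \eqref{gradY}, \eqref{marg} and \eqref{logJ}, this yields
\[
Q(h)\le2\pi\int_{r_0}^\infty c(r,r)\,m\,r\,dr=2\pi\int_0^\infty J\,dr .
\]

\smallskip\noindent{\bf Step 4.} By \eqref{gm} and the monotonicity of $g$,
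\[
\lim_{T\to\infty}h(0)=\int\Big(\int_{p(s)}^\infty g\Big)dm(s)\ge\int_0^\infty J\,dr-\int(p(s)-s)V'(s)^2ds .
\]
The supremum in the lemma is thus at least $2\pi\int J\,dr-4\pi\int(p-s)V'^2ds$. Finally, the coarea formula and equimeasurability give
\[
\int_{\{\delta<f<1-\delta\}}\big(|\nabla f|-\gamma(f)\big)^2dx=\int_{\R^2}|\nabla v|^2dx-4\pi\int pV'^2ds+2\pi\int sV'^2ds .
\]
Combining the last two statements proves the lemma.
\end{proof}

\section{Proof of the main result}\label{s:proof}

We now prove Theorem~\ref{t}.

\smallskip\noindent{\bf Step 1: existence of a profile.} Let $b_0=1$. By \eqref{ric}, $F_{-1}=r/\sqrt{4+r^2}$ is a subsolution of \eqref{eqF} with $b=b_0$. Given $b_k\in\cB$ and a subsolution $F_{k-1}$, Lemma~\ref{l:F} provides a solution $F_k\in\cF$ with $F_k\ge F_{k-1}$. Lemma~\ref{l:b}, applied to $F_k$, provides $b_{k+1}\in\cB$, and its comparison statement shows that $b_{k+1}\le b_k$. Hence $F_k$ is a subsolution for $b_{k+1}$, and the iteration continues.

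Since $1-b_k\le r/\Lambda$, equation \eqref{ric} gives $1-y_k\le2r/\Lambda+r^2/2$. As $\phi_k(1)\le1$, we get $\phi_k\le\phi_k(0)\le e^{2/\Lambda+1/4}$. By Lemma~\ref{l:R} the functions $U_k$ are uniformly bounded as well. Interior estimates for \eqref{eqphi} and \eqref{eqU} then bound all derivatives locally, so the monotone sequences $\phi_k$ and $U_k$ converge in $C^\infty_{\rm loc}(\R^4)$. The limit satisfies \eqref{eqF}, $U=\cR\phi^2$, and the inequalities defining $\cF$ and $\cB$. As in Lemma~\ref{l:F}, $\phi,\rho\in C_b^2$. Thus $(F,b)$ is a profile.

\smallskip\noindent{\bf Step 2: strict monotonicity and decay.} If $y$ vanished at some point, $F$ would equal $1$ from there on, contrary to \eqref{eqF} and $b>0$. Hence $F'>0$. Since $w>0$ and $B\ge0$, the field $B=a'/r$ is strictly decreasing and positive.

Lemma~\ref{l:b} gives $b\sim\Lambda(2\xi)^{-1/2}$. As $b$ is convex in $\xi$, this relation may be differentiated, and $B\sim\Lambda r^{-3}$. In $\R^2$ we have
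\[
\big(-\Delta+F(1+F)\big)(1-F)=b^2F/r^2\sim\Lambda^2r^{-4}.
\]
Comparison with $(\frac12\Lambda^2\pm\varepsilon)r^{-4}\pm C_\varepsilon e^{-r}$ outside a large disk completes the proof of \eqref{decay}.

Define $(u_0,A_0)$ as in the theorem, and put $q_0=b\nabla\vartheta$ and $j_0=F^2q_0$. Then $j_0\in L^{4/3}\subset\dot H^{-1/2}$. Since $U$ vanishes at infinity, \eqref{eqU} gives $A_0=\Lambda^{-1}|\nabla|^{-1}j_0\in\dot H^{1/2}$. Thus
\begin{equation}\label{j0}
\Lambda\langle A_0,A\rangle_{1/2}=\int_{\R^2}j_0\cdot A\,dx\qquad\text{for all }A\in\dot H^{1/2}.
\end{equation}
Taking $A=A_0$ and using \eqref{n}, we find $E(u_0,A_0)=I(F)$, where
\[
I(V):=2\pi\int_0^\infty\Big(r^2V'^2+\frac{V^2}{1+nV^2}+r^2W(V)\Big)\frac{dr}r .
\]
This is finite by \eqref{decay} and the bound $rF'^2\le FF'$. So $(u_0,A_0)\in\cA$ is a smooth solution of \eqref{EL}.

\smallskip\noindent{\bf Step 3: the radial inequality.} We claim that $I(V)\ge I(F)$ for every nondecreasing Lipschitz function $V$ with $V(0)=0$ and $V(\infty)=1$, with equality only for $V=F$. Define $\Gamma\in C[0,1]$ by $\Gamma(F(r))=rF'(r)$, and put
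\[
M(t,r)=\frac{t^2}{1+n(r)t^2}+r^2W(t)-\Gamma(t)^2 .
\]
Then
\begin{equation}\label{calib}
\frac{I(V)}{2\pi}=2\int_0^1\Gamma\,dt+\int_0^\infty\Big(\big(rV'-\Gamma(V)\big)^2+M(V,r)\Big)\frac{dr}r .
\end{equation}
For $t=F(s)$, equations \eqref{eqF} and \eqref{n} give
\[
\partial_tM(t,r)=2t\big(D_t(r)-D_t(s)\big),\qquad D_t(r):=\frac1{(1+n(r)t^2)^2}-r^2(1-t^2).
\]
By Lemma~\ref{l:n}, $D_t$ is strictly decreasing. Hence $M(\cdot,r)$ has its unique minimum over $[0,1]$ at $t=F(r)$, and the claim follows from \eqref{calib}.

\smallskip\noindent{\bf Step 4: minimality.} Let $(u,A)\in\cA$ with $u$ regular. We combine Lemmas~\ref{l:unw} and~\ref{l:rearr} and note that rearrangement preserves $\int W(f)\,dx$. Letting $\delta\downarrow0$ through regular values, we obtain by monotone convergence
\begin{equation}\label{final}
E(u,A)\ge I(f^*)+\int_{\{0<f<1\}}\big(|\nabla f|-\gamma(f)\big)^2dx .
\end{equation}
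By Step 3, $E(u,A)\ge E(u_0,A_0)$. Lemma~\ref{l:approx} extends this inequality to all of $\cA$.

\smallskip\noindent{\bf Step 5: uniqueness.} Let $(u,A)$ be any minimizer. Then $|u|\le1$, since otherwise truncation would lower the energy. The degree is unaffected by compactly supported variations, so $(u,A)$ solves \eqref{EL}. No pressure term appears in the second equation, because the first makes the current divergence free. The second equation gives $\nabla A\in L^2$, hence $A\in L^p$ for $4\le p<\infty$. Interior estimates for the first equation give $\nabla u\in L^\infty$, and bootstrapping gives smoothness. As $1-|u|^2\in L^2$, the function $u$ is regular.

Equality in \eqref{final} and in Step 3 now shows that $f^*=F$ and that $|\nabla F^{-1}(f)|=1$ on $\{0<f<1\}$. After a translation, $u(0)=0$. Integrating along rays gives $f(x)\le F(|x|)$. The two functions have the same finite potential energy, so $f(x)=F(|x|)$. In particular, the origin is the only zero of $u$, and its degree is $d=\deg u$.

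Let $H(r)=\int_r^\infty F^2b\,ds/s$, so that $j_0=-\nabla^\perp H$. Apply Stokes' theorem as in \eqref{dual} to $\min\{(H-\varepsilon)_+,H(0)-2\varepsilon\}$ and let $\varepsilon\to0$. With \eqref{j0} this gives
\[
\int_{\R^2}F^2q_0\cdot q\,dx+\Lambda\langle A_0,A\rangle_{1/2}=2\pi d\,H(0).
\]
The left-hand side is a scalar product of $(q_0,A_0)$ and $(q,A)$. The same identity for $(u_0,A_0)$ shows that $(q_0,A_0)$ has squared norm $2\pi H(0)$. So does $(q,A)$, because the energies are equal. Since $d\neq0$, the Cauchy--Schwarz inequality forces $d=\pm1$ and $(q,A)=d(q_0,A_0)$. Hence $\nabla\chi=\pm\nabla\vartheta$, that is, $u=e^{i\alpha}F(r)e^{\pm i\vartheta}$ with $\alpha\in\R$, and $A=\pm A_0$. The theorem is proved.\hfill$\square$

\medskip

Theorem~\ref{t} leaves open whether $E$ has minimizers of a prescribed degree $|d|\ge2$. Distant Pearl vortices repel each other for every $\Lambda$, while overlapping cores may attract when $\Lambda$ is small, so the answer should depend on both $\Lambda$ and $d$. Another natural question concerns films of finite thickness, in which the order parameter varies across the film. There the vortices are curves, and Lemmas~\ref{l:unw} and~\ref{l:rearr} have no obvious analogue.

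\appendix
\section{The linear operator}
\setcounter{theorem}{0}
\renewcommand{\thetheorem}{A.\arabic{theorem}}

Let $P_z$ be the Poisson semigroup on $\R^4$, and let $\cG=\int_0^\infty e^{-z}P_{\Lambda z}\,dz=(1+\Lambda|\nabla|)^{-1}$.

\begin{lemma}\label{l:R}
Let $\rho$ be continuous, radial and nondecreasing on $\R^4$, with $r^2/(4+r^2)\le\rho\le1$.
\begin{enumerate}
\item[(i)] For $S\in C_b$ the equation $V=\cG[(1-\rho)V+S]$ has a unique bounded solution $V=\cR S$, and $\|\cR S\|_\infty\le C(\Lambda)\|S\|_\infty$. If $S\ge0$ and $S\not\equiv0$, then $\cR S>0$. If, in addition, $S$ is radially nonincreasing, then so is $\cR S$.
\item[(ii)] For $V\in C_b^2$ the equation in (i) is equivalent to $(\Lambda|\nabla|+\rho)V=S$. If $\rho,S\in C^\infty\cap C_b^2$, then $\cR S\in C^\infty\cap C^2_b$.
\item[(iii)] We have $\cG r^{-2}=r^{-2}-\Lambda\cG r^{-3}$ and $\cG r^{-2}\le1/(\Lambda r)$. If $0\le S\le Cr^{-3}$ and $r^3S\to c$ at infinity, then $r^3\cG S\to c$.
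\end{enumerate}
\end{lemma}

\begin{proof}
The operator $\cG$ is convolution with a positive, radially decreasing probability density bounded by $C|x|^{-5}$. Products and convolutions of nonnegative, radially nonincreasing functions are radially nonincreasing. Hence the norm of $V\mapsto\cG[(1-\rho)V]$ on $L^\infty$ is at most $\cG[4/(4+r^2)](0)<1$, and the Neumann series gives (i).

The first statement in (ii) is the resolvent identity for $P_z$. Applying the bound in (i) to difference quotients gives $\cR S\in C_b^2$. Smoothness follows from local regularity for the Neumann problem satisfied by the Poisson extension.

In $\R^4$ we have $|\nabla|r^{-2}=r^{-3}$ and $|\nabla|r^{-1}=r^{-2}$. This gives the first identity in (iii), as well as $\Lambda\cG r^{-2}=r^{-1}-\cG r^{-1}\le r^{-1}$. For the last statement, write $\cG S(x)$ as an integral of $S(x-x')$ against the kernel at $x'$. The region $|x'|\le|x|/2$ contributes $(c+o(1))|x|^{-3}$ by dominated convergence. The rest is bounded by
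\[
C\int_{|x'|>|x|/2}|x'|^{-5}|x-x'|^{-3}dx'=C'|x|^{-4}.\qedhere
\]
\end{proof}

\end{document}
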